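\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\G{{\mathcal G}}
\def\I{{\mathcal I}}
\def\eps{\varepsilon}
\def\ph{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Expected number of limit cycles for random polynomial vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Smale's version of Hilbert's sixteenth problem asks whether the number of limit cycles of a planar vector field of degree $n$ is bounded by a power of $n$. We prove that this is true on average. If any field of degree $n$ is rotated through a uniformly distributed angle, then the expected number of its limit cycles is $O(n^6\log n)$, with an absolute constant. The same bound follows whenever the two components are independent copies of a centered Gaussian polynomial. For the Kostlan ensemble, where Lundberg found a linear lower bound, we show that the expected number of limit cycles in the whole plane is $cn+o(n)$ with $0<c<\infty$. For fields spanned by orthogonal polynomials, we obtain a local law of order $n^2$ whose density is a universal function of the equilibrium densities.
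\end{abstract}

\section{Introduction}

The second part of Hilbert's sixteenth problem concerns the limit cycles, or isolated closed orbits, of the system
\[
\dot x=P(x,y),\qquad \dot y=Q(x,y),
\]
where $P$ and $Q$ are real polynomials of degree at most $n$. Finiteness of their number for an individual system is the subject of the monographs of Ilyashenko \cite{Il} and \'Ecalle \cite{Ec}, which are not used below. Christopher and Lloyd \cite{CL} constructed systems for which this number has order $n^2\log n$, and Smale \cite{Sm} asked in his thirteenth problem for an upper bound $n^q$. For the infinitesimal version of the problem, on zeros of Abelian integrals, Binyamini, Novikov and Yakovenko \cite{BNY} obtained a doubly exponential bound.

The corresponding question for random $P$ and $Q$ goes back to Khovanskii and to Brudnyi \cite{Br}, who estimated the expected number of small limit cycles near a randomly perturbed center. Perturbed centers were studied further by Lundberg \cite{Lu} and by Krishnapur, Lundberg and Nguyen \cite{KLN}. Lundberg also considered the global problem. He proved a lower bound of order $n$ for the Kostlan ensemble, and left the upper bound open. As far as we know, no polynomial upper bound for the expected total number of limit cycles was available for any of the standard ensembles.

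Much more is known about real zeros. Lubinsky, Pritsker and Xie \cite{LPX} found their expected number for random orthogonal polynomials in three steps. They wrote the integral formula of Kac \cite{Ka} in terms of differentiated reproducing kernels, evaluated it in the bulk by means of universality limits, and showed separately that the rest of the line is negligible. We use the same universality limits in the proof of Theorem \ref{thm2.4}. The first step has no direct analogue here, because limit cycles are fixed points of a return map that is neither explicit nor Gaussian. Nevertheless, their total length is controlled by the integrand of Kac's formula.

We identify $\R^2$ with $\C$ and write a vector field as $X=P+iQ$. The number of its limit cycles is denoted by $N(X)$, and $dz$ is the element of area.

\begin{proposition}\label{prop1.1}
Let $g_1,\ldots,g_m$ be smooth real functions on $\R^2$ without a common zero, and let
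\begin{equation}\label{1.1}
X(z)=\sum_{j=1}^m (\xi_j+i\xi_j')\,g_j(z),
\end{equation}
where $\xi_j,\xi_j'$ are independent standard Gaussian variables. For any open set $U$, the total length $L(U)$ of the limit cycles of $X$ contained in $U$ satisfies
\begin{equation}\label{1.2}
\E[L(U)]\le\frac1{\sqrt{2\pi}}\int_U\frac{\sqrt{A(z)C(z)-|B(z)|^2}}{A(z)}\,dz,
\end{equation}
where $A=\sum g_j^2$, $B=\sum g_j\nabla g_j$ and $C=\sum|\nabla g_j|^2$.
\end{proposition}

The reason is that the rotated fields
\[
X_\theta(z)=e^{i\theta}X(z)
\]
all have the law of $X$, while their closed orbits are mutually disjoint, as Duff \cite{Du} observed. Averaging over $\theta$ and applying the divergence theorem between neighboring closed orbits turns the sum over limit cycles into an area integral.

\section{Random polynomial vector fields}

Our main result needs no randomness other than the angle of rotation.

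\begin{theorem}\label{thm2.1}
There is an absolute constant $C$ such that every polynomial vector field $X$ of degree at most $n$, $n\ge2$, satisfies
\begin{equation}\label{2.1}
\frac1\pi\int_0^\pi N(X_\theta)\,d\theta\le Cn^6\log n.
\end{equation}
\end{theorem}

Thus for every $X$ and every $\eps\in(0,1)$, all rotations outside a set of angles of measure $\pi\eps$ have at most $C\eps^{-1}n^6\log n$ limit cycles. We also obtain an affirmative answer to Smale's question in the mean.

\begin{corollary}\label{cor2.2}
Let $g_1,\ldots,g_m$ be linearly independent real polynomials of degree at most $n$, $n\ge 2$. Then the Gaussian field \eqref{1.1} satisfies $\E[N(X)]\le Cn^6\log n$. If $\xi_j,\xi_j'$ are instead independent and uniform on $[-1,1]$, then $\E[N(X)]\le Cn^8\log n$. The constant $C$ is absolute.
\end{corollary}

Exact asymptotics can be found when the reproducing kernel has a scaling limit. The Kostlan field of degree $n$ is the field \eqref{1.1} with the basis
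\[
\Big(\frac{n!}{j!\,k!\,(n-j-k)!}\Big)^{1/2}x^jy^k,\qquad j+k\le n.
\]
The next theorem shows that the lower bound of \cite{Lu} has the correct order, and that the limit exists.

\begin{theorem}\label{thm2.3}
There is a constant $c_K\in(0,\infty)$ such that the Kostlan fields $X_n$ satisfy
\[
\lim_{n\to\infty}\frac1n\,\E[N(X_n)]=c_K.
\]
\end{theorem}

To describe the constants, let $k$ be a smooth stationary covariance function on $\R^2$ with $k(0)=1$. Consider the field whose components are independent centered Gaussian functions with covariance $k$, and let $\I(k)$ be its expected number of limit cycles per unit area. Here a cycle $\gamma$ is counted at the center $p(\gamma)$ of the smallest rectangle that contains it and has sides parallel to the axes. We shall see that
\[
c_K=\int_{\R^2}\I\big(e^{-q_z/2}\big)\,dz,\qquad q_z(u)=\frac{|u|^2}{1+|z|^2}-\frac{(z\cdot u)^2}{(1+|z|^2)^2}.
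\]

Orthogonal polynomials give many more limit cycles. Let $W(x)=e^{-|x|^\kappa}$, $\kappa>1$, be a Freud weight, and let $p_j$ be the orthonormal polynomials for $W^2(x)\,dx$. The Mhaskar--Rakhmanov--Saff numbers and the Ullman density are
\[
a_n=\Big(n\int_0^1\frac{t^{\kappa-1}\,dt}{\sqrt{1-t^2}}\Big)^{1/\kappa},\qquad
\sigma(x)=\frac\kappa\pi\int_{|x|}^1\frac{t^{\kappa-1}\,dt}{\sqrt{t^2-x^2}},\quad |x|<1.
\]
Put $S(t)=\sin(\pi t)/(\pi t)$, and let $h(t)$, $t>0$, be the value of $\I$ for the covariance $S(u_1\sqrt t)S(u_2/\sqrt t)$. The function $h$ does not depend on the weight. We write $N(X,E)$ for the number of limit cycles of $X$ that meet a set $E$.

\begin{theorem}\label{thm2.4}
Let $X_n$ be the field \eqref{1.1} with the basis $p_j(a_nx)p_k(a_ny)$, $0\le j,k<n$. If $E\subset(-1,1)^2$ is compact and $\partial E$ has area zero, then
\[
\lim_{n\to\infty}\frac1{n^2}\,\E[N(X_n,E)]=\int_E h\Big(\frac{\sigma(x)}{\sigma(y)}\Big)\sigma(x)\sigma(y)\,dx\,dy .
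\]
Moreover, $0<h(t)<\infty$ for every $t>0$.
\end{theorem}

Both asymptotic results come from Theorem \ref{thm3.6}, which applies to general kernels. Its passage from a local limit to a global count follows the scheme of Nazarov and Sodin \cite{NS} for nodal components.

Theorem \ref{thm2.1} gives no bound at a prescribed angle, so it does not solve Smale's problem for individual fields. Theorem \ref{thm2.4} shows that the exponent in \eqref{2.1} cannot be less than $2$. We do not know the best exponent.

\section{Proofs}

The letters $c$ and $C$ denote positive constants that may change from line to line, and $|E|$ is the area of $E$.

We first recall the facts on rotated fields that we need, see \cite{Du} and \cite{Pe}. Let $X$ be a $C^2$ field. Away from its zeros, put $u_\theta=X_\theta/|X|$ and $\alpha=\arg X$; the gradient $\nabla\alpha$ is well defined. By a \emph{cycle} we mean a closed orbit of one of the fields $X_\theta$, with $\theta$ taken modulo $\pi$. If $\gamma$ is a closed orbit of $X_\theta$ and $\theta'\ne\theta$ modulo $\pi$, then $X_{\theta'}$ crosses $\gamma$ everywhere in the same direction. By the Jordan curve theorem, \emph{distinct cycles are disjoint}. Also, every cycle surrounds a zero of $X$, and meets any arc transversal to its field at most once.

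Let $\gamma_y(t)$ be a $C^1$ family of orbits of $u_{\theta(y)}$, so that $t$ is arclength. Put
\[
\nu=-iu_\theta,\qquad \delta=\nu\cdot\partial_y\gamma_y,\qquad \eta=\theta'(y).
\]
Differentiating the equation $\partial_t\gamma_y=u_{\theta(y)}(\gamma_y)$ in $y$, we find that
\begin{equation}\label{3.1}
\frac{d\delta}{dt}=(\dv u_\theta)\,\delta-\eta,\qquad \dv u_\theta=-\nu\cdot\nabla\alpha .
\end{equation}
Here and below the divergence is taken with $\theta$ fixed.

Now take a cycle. After adding $\pi$ to $\theta$ if necessary, it runs counterclockwise and $\nu$ is its outer normal. Choose a short transversal with a coordinate $y$ that increases outward. Equation \eqref{3.1} with $\delta(0)=0$ and $\eta=1$ shows that the return map has a nonzero derivative in $\theta$. By the implicit function theorem, the nearby cycles form a family $\gamma_y$, where $\gamma_y$ passes through $y$ and belongs to an angle $\theta(y)$ of class $C^1$. For this family $\delta$ is periodic in $t$ and $\delta(0)>0$. In fact $\delta>0$ everywhere. This is clear from \eqref{3.1} if $\eta=0$, and otherwise $\delta$ would cross zero always in the same direction. Hence the family sweeps out an open set with area element $\delta\,dt\,dy$.

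Countably many such families contain all cycles, and we make them disjoint by restricting $y$ to Borel sets. For a Borel collection $\G$ of cycles, let $\G_\theta$ consist of those that are orbits of $X_\theta$. The change of variables formula gives, for measurable $H\ge0$,
\begin{equation}\label{3.2}
\int_0^\pi\sum_{\gamma\in\G_\theta}H(\gamma)\,d\theta=\sum_{\rm families}\ \int_{\{y:\,\gamma_y\in\G\}}H(\gamma_y)\,|\theta'(y)|\,dy .
\end{equation}
We write $\langle\G\rangle=\pi^{-1}\int_0^\pi\#\G_\theta\,d\theta$.

The cycle $\gamma_y$ is hyperbolic exactly when $\theta'(y)\ne0$. By Sard's theorem, all closed orbits of $X_\theta$ are hyperbolic limit cycles for almost every $\theta$. Hyperbolic cycles persist under small $C^1$ perturbations, so their number is lower semicontinuous, which also settles measurability. If the law of $X$ is invariant under the rotations $X\mapsto X_\theta$, and $\G$ consists of the cycles with a given geometric property, then the expected number of limit cycles of $X$ with this property is $\E\langle\G\rangle$.

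\begin{lemma}\label{lem3.1}
Let $O$ be the union of the cycles in $\G$, and let $\theta(z)$ be the angle of the cycle through $z\in O$. If $\rho\ge0$ is of class $C^1$ away from the zeros of $X$, then
\begin{equation}\label{3.3}
\int_0^\pi\sum_{\gamma\in\G_\theta}\oint_\gamma\rho\,dt\,d\theta
\le\int_O\big|\dv(\rho u_\theta)(z)\big|_{\theta=\theta(z)}\,dz
\le\int_O\big(|\nabla\rho|+\rho|\nabla\alpha|\big)\,dz .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{3.1}, the derivative of $\rho\delta$ along $\gamma_y$ is $\dv(\rho u_\theta)\delta-\rho\eta$. Since $\rho\delta$ is periodic,
\[
\eta\oint_{\gamma_y}\rho\,dt=\oint_{\gamma_y}\dv(\rho u_\theta)\,\delta\,dt .
\]
Take absolute values, integrate in $y$, and use \eqref{3.2}. As the cycles are disjoint, each point of $O$ is counted once.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1.1}]
The field $\Xi=X/\sqrt A$ has the same orbits as $X$. Its components have variance one, so $\nabla\Xi(z)$ is independent of $\Xi(z)$. The gradient of each component has mean square $(AC-|B|^2)/A^2$. Given $\Xi(z)$, the vector $\nabla\alpha={\rm Im}(\nabla\Xi/\Xi)$ is distributed as such a gradient divided by $|\Xi(z)|$. Since $\E[1/|\Xi(z)|]=\sqrt{\pi/2}$, we obtain \eqref{1.2} from \eqref{3.3} with $\rho=1$.
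\end{proof}

For a polynomial field, Lemma \ref{lem3.1} gives on average $O(n)$ cycles around a given zero at each dyadic scale. The difficulty in Theorem \ref{thm2.1} is that there are infinitely many scales. We show that outside polynomially many of them, the direction of $X$ is almost preserved by a flow close to dilation, and that this makes $\theta(y)$ almost constant. The first tool is a quantitative form of Picard's theorem. Related estimates on annuli are central in the work of Binyamini and Novikov \cite{BN}.

\begin{lemma}\label{lem3.2}
Let $f$ be holomorphic in the strip $a<{\rm Re}\,r<b$, have period $2\pi iq$, and omit $0$ and $1$. Then the image of the strip $a+\ell\le{\rm Re}\,r\le b-\ell$ has spherical diameter at most $Ce^{-\ell/q}$.
\end{lemma}

\begin{proof}
We may assume that $a,b$ are finite, $q=1$, and $\ell$ exceeds $\ell_0+1$, where $\ell_0$ is a large absolute constant. By Montel's theorem, the spherical derivative of $f$ is at most $C/\ell_0$ on the annulus $a+\ell_0\le{\rm Re}\,r\le b-\ell_0$, taken modulo $2\pi i$. The two boundary circles are therefore mapped into two small spherical discs. The complement of these discs is connected and contains one of $0,1,\infty$, so by the argument principle none of its points is attained on the annulus. The image is connected, and hence has small diameter. After a rotation of the sphere, $|f|\le1$ on the annulus. Cauchy's estimates for the Laurent series in $e^r$ show that $f$ differs from its constant term by at most $2\sum_{j\ge1}e^{-j(\ell-\ell_0)}$ on the smaller strip.
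\end{proof}

Write $z=e^{r+i\ph}$ and $\beta=\arg(X(z)/z)$. This change of variables is conformal. Hence \eqref{3.1}--\eqref{3.3} also hold on the cylinder with the flat metric $dr^2+d\ph^2$, with $\beta$ in place of $\alpha$ and
\[
u_\theta=(\cos\psi,\sin\psi),\qquad \nu=(\sin\psi,-\cos\psi),\qquad \psi=\beta+\theta .
\]
We use this metric in the next lemma and in the proof of Theorem \ref{thm2.1}. The lemma constructs a Lipschitz vector field that follows the roots of a polynomial, a device known from Lipschitz equisingularity \cite{Mo}.

\begin{lemma}\label{lem3.3}
There are absolute constants $c,C,C_0>0$ with the following property. Let $X$ have degree at most $n$, $n\ge2$, and finitely many zeros, and suppose that $\beta_\ph\not\equiv0$. Then there is a nonempty set $\Sigma\subset\R$ of at most $Cn^2$ points for which the following holds.

Let $\gamma$ be a closed orbit of $X_\theta$ that runs counterclockwise around the origin, and let $I$ be the range of $r$ on $\gamma$. Assume that $\ell=\dist(I,\Sigma)\ge C_0n\log n$, and put $\eps=e^{-c\ell/n}$. Then there exist a Lipschitz function $\mu(r,\ph)$, $r\in I$, with $|\mu|\le\eps$, and a union $\Omega$ of at most $Cn$ arcs of length at most $C\sqrt\eps$, such that almost everywhere on $\gamma$,
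\begin{equation}\label{3.4}
|\beta_r+\mu\beta_\ph|+\Big|\frac{d\mu}{dt}\Big|\le Cn^3\big(\sqrt\eps+|\sin\psi|\,{\bf 1}_\Omega(\ph)\big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the roots.} With $s=e^r$ and $w=e^{i\ph}$, the function $F(s,w)=X(z)/w$ is a polynomial in $s$, $w$ and $1/w$. Let $F^*(s,w)=\overline{F(\bar s,1/\bar w)}$ and $G=F_wF^*-FF^*_w$. For real $r$ and $\ph$,
\[
e^{2i\beta}=\frac F{F^*},\qquad \beta_\ph=\frac{wG}{2FF^*}.
\]
The product $(w-1)FF^*(F^2-F^{*2})G$ is not identically zero. Multiply it by a power of $w$ to get a polynomial divisible by $w$, and let $R(s,w)$ be the square-free part of the result. Its degree is $O(n)$. Let $\Sigma$ consist of $0$ and the numbers $\log|s|$, where $s\ne0$ is a zero of the leading coefficient or of the discriminant of $R$ with respect to $w$.

Let $(a,b)$ be the component of $\R\setminus\Sigma$ that contains $I$. In the strip $a<{\rm Re}\,r<b$, the $O(n)$ roots $w_k(r)$ of $R(e^r,\cdot)$ are holomorphic and never meet. Two of them are the constants $0$ and $1$, and each has a period $2\pi iq$ with $q=O(n)$. Each factor of $R$ vanishes along a given root either identically or nowhere.

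For real $r$, the reflection $w\mapsto1/\bar w$ permutes the nonzero roots, and the permutation is independent of $r$ by continuity. A root that lies on the unit circle for one real $r$ thus stays there. We write such a root as $e^{i\ph_k(r)}$, and call the curve $\ph=\ph_k(r)$ a \emph{wall}. Since $X$ has finitely many zeros, $F$ and $F^*$ do not vanish along a wall. Hence $X\neq0$ for $a<r<b$. Moreover, along the root that defines a wall, $F/F^*$ either equals $1$ identically or omits $0,1,\infty$ in the strip.

Let $T=\{r:\dist({\rm Re}\,r,I)\le\ell/2\}$. Choose $c$ small and then $C_0$ large, so that $\eps$ is small. By Lemma \ref{lem3.2}, every $w_k$, and $F/F^*$ along every wall, maps $T$ to a set of spherical diameter at most $\eps^2$. Call $w_k$ \emph{near} if $w_k(T)$ meets $\{3/4\le|w|\le4/3\}$, and then put $v_k=w_k'/(iw_k)$. Cauchy's estimates give, on $I$,
\begin{equation}\label{3.5}
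|w_k'|,\ |v_k|,\ |v_k'|\le\eps\quad\text{for near roots},\qquad
\Big|\frac d{dr}\beta(r,\ph_k(r))\Big|\le\eps\quad\text{for walls}.
\end{equation}
Also, the oscillation of $\beta$ along a wall over $I$ is at most $\eps$.

We claim that
\begin{equation}\label{3.6}
|w_k'-w_l'|\le Cn^2|w_k-w_l|\quad\text{on $I$, for all }k,l.
\end{equation}
Suppose that $f=w_k-w_l$ is not constant. If $f(r)=\zeta$, then the distinct branches $w_k$ and $w_l+\zeta$ of the square-free part of $R(s,w)R(s,w-\zeta)$ meet. Thus $e^r$ is one of the $O(n^2)$ zeros of its discriminant. In a unit disc centered on $I$, the function $f$ therefore has no zeros and takes each value $O(n^2)$ times. The image of this disc under $\log f$ contains no disc of radius $Cn^2$, and Bloch's theorem gives \eqref{3.6}.

\emph{Step 2: the function $\mu$.} By \eqref{3.5} and \eqref{3.6}, the near roots satisfy $|v_k-v_l|\le H|w_k-w_l|$ with $H=Cn^2\ge1$. Define
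\[
\mu(r,\ph)=\min\Big\{\eps,\ \min_{w_k\text{ near}}\big({\rm Re}\,v_k(r)+H|e^{i\ph}-w_k(r)|\big)\Big\},\qquad Y=\partial_r+\mu\,\partial_\ph .
\]
Then $|\mu|\le\eps$, and $\mu$ is Lipschitz with constant $H$ in $\ph$ and $2H\eps$ in $r$. For a near root and $w=e^{i\ph}$, the triangle inequality gives $|\mu-{\rm Re}\,v_k|\le H|w-w_k|$. The reflected root is also near and has velocity $\bar v_k$, so that
\[
2|{\rm Im}\,v_k|\le H|w_k-1/\bar w_k|\le CH|w-w_k|.
\]
Since $Y(w-w_k)=i\mu(w-w_k)+iw_k(\mu-v_k)$, we obtain
\[
|Y(w-w_k)|\le Cn^2|w-w_k|.
\]
This also holds for the other roots, because they satisfy $|w-w_k|\ge c(1+|w_k|)$, and $|w_k'|\le Cn^2|w_k|$ by \eqref{3.6} with $w_l=0$.

We can factor $\beta_\ph=f_0(s)\prod_k(w-w_k)^{e_k}$, where $\sum|e_k|=O(n)$ and $f_0$ is rational of degree $O(n)$. Every nonzero zero or pole of $f_0$ has $\log|s|\in\Sigma$, so $|sf_0'/f_0|\le Cn$ for $r\in I$. It follows that $|Y\beta_\ph|\le Cn^3|\beta_\ph|$. Hence for $r\in I$ and almost every $\ph$,
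\begin{equation}\label{3.7}
|\partial_\ph(Y\beta)|=|Y\beta_\ph+\mu_\ph\beta_\ph|\le Cn^3|\beta_\ph|.
\end{equation}

\emph{Step 3: an estimate valid everywhere.} Each wall passes from the inside of $\gamma$ to the outside. At some crossing we therefore have $(1,\ph_k')\cdot\nu=\sin\psi-\ph_k'\cos\psi\ge0$. As $|\ph_k'|=|v_k|\le\eps$ and $\beta$ oscillates by at most $\eps$ along the wall, we get $\sin\psi\ge-2\eps$ on every wall for $r\in I$.

Fix $r\in I$. On this circle, the critical points of $\beta$ and the points with $\beta\in(\pi/2)\Z$ all lie on walls. Suppose that the range of a continuous lift of $\psi$ met a component of $\{\sin<-2\eps\}$. This component is an open interval of length greater than $\pi/2$, so it would contain either an extreme value of $\psi$ or an attained value from $\theta+(\pi/2)\Z$. Both are impossible. Thus we may take $-3\eps\le\psi\le\pi+3\eps$ on the circle.

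Starting from any point, follow the circle in the direction in which $\psi$ moves toward the nearer end of this interval, and stop at the first critical point. Along this path $\int|\beta_\ph|\,d\ph\le2|\sin\psi|+3\eps$, with $\psi$ evaluated at the starting point. At the critical point $Y\beta=\beta_r$ is the derivative of $\beta$ along a wall. By \eqref{3.5} and \eqref{3.7},
\[
|Y\beta|\le Cn^3(|\sin\psi|+\eps).
\]
The Lipschitz bounds for $\mu$ give the same estimate for $|d\mu/dt|$.

\emph{Step 4: an estimate away from the roots.} Let $\Omega$ be a union of $O(n)$ closed arcs of length $O(\sqrt\eps)$ that contains every $\ph$ for which $e^{i\ph}$ is within $\sqrt\eps$ of some $w_k(T)$. Suppose that $\ph\notin\Omega$ and $r\in I$. Then $\mu=\eps$ near this point, and $|\beta_\ph|\le|F_w/F|\le Cn/\sqrt\eps$. The polynomial $F(\cdot,e^{i\ph})$ has no zeros $s_j$ with $|\log|s_j|-r|\le\ell/2$, so
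\[
|\beta_r|\le\sum_j\Big|{\rm Im}\,\frac s{s-s_j}\Big|\le Cne^{-\ell/2}.
\]
Thus $|Y\beta|\le Cn\sqrt\eps$ and $d\mu/dt=0$ outside $\Omega$. Together with Step 3, this proves \eqref{3.4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2.1}]
By the persistence of hyperbolic cycles and Fatou's lemma, it suffices to treat a dense set of fields. We may thus assume that $X$ has at most $n^2$ zeros, and that its homogeneous part of degree $n$, divided by $z$, has nonconstant argument modulo $\pi$. Then $\beta_\ph\not\equiv0$ for every choice of the origin. Place the origin at a zero, and let $\G$ consist of the cycles that surround it. It is enough to prove that $\langle\G\rangle\le Cn^4\log n$.

On a ray $\ph={\rm const}$ or a circle $r={\rm const}$, the angle $\beta$ takes almost every value modulo $\pi$ at most $2n+2$ times. Hence $\iint|\nabla\beta|\,dr\,d\ph\le Cn$ over any band $|r-r_0|\le3$. Let $\rho(r)$ be a standard cutoff supported in this band and equal to $1$ for $|r-r_0|\le2$. A cycle of $\G$ that meets $\{|r-r_0|\le1\}$ has $\oint\rho\,dt\ge1$. By Lemma \ref{lem3.1}, such cycles contribute at most $Cn$ to $\langle\G\rangle$. Put $L=C_1n\log n$, where $C_1\ge C_0$ is a large absolute constant. The set $\{\dist(r,\Sigma)\le L\}$ is covered by $O(n^2L)$ unit intervals, so the cycles that meet it contribute $O(n^4\log n)$.

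Let $\gamma=\gamma_y$ be any other cycle of $\G$, and apply Lemma \ref{lem3.3}, with $I=[r_-,r_+]$. Put $Y=(1,\mu)$ and
\[
J=Y\cdot\nu=\sin\psi-\mu\cos\psi .
\]
Along $\gamma$ we have $dJ/dt=(Y\cdot u_\theta)(u_\theta\cdot\nabla\beta)-\cos\psi\,d\mu/dt$. Since $\dv u_\theta=-\nu\cdot\nabla\beta$, this reads
\[
\frac{dJ}{dt}=(\dv u_\theta)J+b,\qquad b=\beta_r+\mu\beta_\ph-\cos\psi\,\frac{d\mu}{dt}.
\]
By \eqref{3.1} and \eqref{3.4}, the function $g=\delta/J$ satisfies
\begin{equation}\label{3.8}
J\frac{dg}{dt}=-\eta-bg,\qquad |b|\le Cn^3\big(\sqrt\eps+J\,{\bf 1}_\Omega(\ph)\big)
\end{equation}
on the part of $\gamma$ where $J>0$. This part contains the points where $r=r_\pm$, since $\nu=(1,0)$ and $J=1$ there. As $g\to\infty$ when $J\to0$, the function $g$ attains its minimum $g_0>0$ at some $t_0$.

Move from $t_0$ forward if $\eta\ge0$ and backward if $\eta<0$, and use the time $\tau=\int|dt|/J$. Then
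\begin{equation}\label{3.9}
\frac{dg}{d\tau}\le-|\eta|+|b|g .
\end{equation}
Consider an initial arc on which $J>0$ and $\tau\le1$. Its length is at most $2$, because $J\le2$. On this arc the function $\ph(t_0)+\int_{t_0}^tJ\,dt$ is monotone, varies by at most $4$, and differs from $\ph(t)$ by at most $2\eps$. Therefore $\int J{\bf 1}_\Omega|dt|\le Cn\sqrt\eps$. By the Cauchy--Schwarz inequality,
\[
\int J{\bf 1}_\Omega\,d\tau\le\Big(\int J^2{\bf 1}_\Omega\,d\tau\Big)^{1/2}=\Big(\int J{\bf 1}_\Omega\,|dt|\Big)^{1/2}\le C\sqrt n\,\eps^{1/4}.
\]
Thus \eqref{3.8} gives $\int|b|\,d\tau\le Cn^4\eps^{1/4}$, which is at most $1$ if $C_1$ is large. Gronwall's inequality now yields $g\le3g_0$ on the arc. In particular $J$ stays away from zero, and the arc can be continued up to $\tau=1$. There $g\ge g_0$, so integrating \eqref{3.9} gives
\[
|\theta'(y)|=|\eta|\le Cn^4\eps^{1/4}g_0 .
\]

The functions $r_\pm(y)$ are locally Lipschitz. Where they are differentiable, $r_\pm'(y)$ equals the value of $\delta=g$ at a point with $r=r_\pm$, so $g_0\le r_\pm'(y)$. Also $\dist(I,\Sigma)$ is attained at $r_-$ or $r_+$. Hence for almost every $y$ under consideration,
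\[
|\theta'(y)|\le Cn^4\sum_\pm e^{-c\dist(r_\pm(y),\Sigma)/(4n)}\,r_\pm'(y).
\]
The cycles of $\G$ are disjoint and surround the origin, so they are nested, and each of $r_-,r_+$ is injective on $\G$. By \eqref{3.2}, the remaining cycles contribute at most
\[
Cn^4\int_{\dist(r,\Sigma)\ge L}e^{-c\dist(r,\Sigma)/(4n)}\,dr\le Cn^7e^{-cL/(4n)}\le C
\]
when $C_1$ is large. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2.2}]
In the Gaussian case $X_\theta$ has the law of $X$, and we take expectations in \eqref{2.1}. In the uniform case let $K=[-1,1]^{2m}\subset\C^m$ be the cube of coefficients. For $0\le\theta\le1/m$ we have $e^{-i\theta}K\subset(1+1/m)K$, and so
\[
\int_KN(X)\,dX\le\int_{(1+1/m)K}N(X_\theta)\,dX .
\]
Averaging over these $\theta$ gives $\E[N(X)]\le Cm(1+1/m)^{2m}n^6\log n$, and $m=O(n^2)$.
\end{proof}

We turn to the asymptotic results. A \emph{normalized Gaussian field} $\Xi$ is one whose components are independent copies of a smooth centered Gaussian function on $\R^2$ of variance one. Let $\Lambda(z)$ be the covariance matrix of the gradient of a component. Since $D\Xi(z)$ is independent of $\Xi(z)$, the Kac--Rice formula \cite[Chapter 6]{AW} takes the form
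\begin{equation}\label{3.10}
\E\,\#\{z\in V:\Xi(z)=0,\ D\Xi(z)\in\mathcal A\}=\frac1{2\pi}\int_V\E\big[|\det D\Xi(z)|\,{\bf 1}_{\mathcal A}(D\Xi(z))\big]\,dz
\end{equation}
for open sets $\mathcal A$ of matrices, and almost surely all zeros are nondegenerate. In particular, the density of zeros is $\sqrt{\det\Lambda}/(2\pi)$. It will be important that the next lemma requires no lower bound for $\Lambda$.

\begin{lemma}\label{lem3.4}
Let $0<\eps\le1\le D$, let $E$ be compact, and let $V$ be its $4D$-neighborhood. Suppose that on $V$ the derivatives of a normalized Gaussian field $\Xi$ up to order four have variances at most $M$, and that $\sqrt{\det\Lambda}\le\omega$. Then the expected numbers of limit cycles that meet $E$ and have diameters in $(0,\eps]$, $(\eps,D]$ and $(D,\infty)$ are at most
\[
C\eps^{1/8}|V|,\qquad C\eps^{-1}(\omega D^2)^{1/3}|V|\qquad\text{and}\qquad CD^{-1}|V|,
\]
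respectively, where $C$ depends only on $M$.
\end{lemma}

\begin{proof}
Since $|\nabla\alpha|\le|D\Xi|/|\Xi|$, the moments $\E[|\nabla\alpha(z)|^p]$ are bounded on $V$ for each $p\in[1,2)$.

For the large cycles, apply \eqref{3.3} with a cutoff $\rho$ that is supported in $V$, equals $1$ within distance $D$ of $E$, and has bounded gradient. Each of these cycles has $\oint\rho\,dt\ge D/2$, which gives the third bound.

Every point of a cycle of diameter at most $D$ lies within distance $D$ of a zero. For a given point within distance $D$ of $E$, this event has probability at most $C\omega D^2$ by \eqref{3.10}. The second bound follows from \eqref{3.3} with $\rho=1$ and H\"older's inequality with $p=3/2$.

For the first bound it suffices, by dyadic summation and the second bound, to treat diameters in $(\eps/2,\eps]$ for small $\eps$. Call a point $z$ within distance $1$ of $E$ \emph{bad} if the norm of $D^2\Xi$ exceeds $\eps^{-1/4}$ somewhere within distance $1$ of $z$, or if within distance $\eps$ of $z$ there is a zero at which the least singular value of $D\Xi$ is less than $\sqrt\eps$. The first event has probability smaller than any power of $\eps$, by the Sobolev embedding $H^4\subset C^2$ and Markov's inequality. The second has probability $O(\eps^{5/2})$ by \eqref{3.10}. H\"older's inequality with $p=20/11$ gives
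\[
\E\big[|\nabla\alpha(z)|\,{\bf 1}_{\{z\text{ is bad}\}}\big]\le C\eps^{9/8}.
\]
By \eqref{3.3} with $\rho=1$, the cycles that consist entirely of bad points contribute at most $C\eps^{1/8}|V|$.

Any other cycle $\gamma$ surrounds a zero $z_0$ such that, in the disc $|z-z_0|\le\eps$ containing $\gamma$, we have $|D^2\Xi|\le\eps^{-1/4}$ and $|\Xi(z)|\ge\frac12\sqrt\eps\,|z-z_0|$. Hence $\oint_\gamma|\Xi|\,dt\ge c\eps^{5/2}$. If $\gamma$ is an orbit of $\Xi_\theta$, then $\dv\Xi_\theta$ vanishes somewhere inside $\gamma$, so $|\dv\Xi_\theta|\le C\eps^{3/4}$ on $\gamma$. Let $\G$ consist of these cycles for a fixed $z_0$. The first inequality in \eqref{3.3} with $\rho=|\Xi|$ gives
\[
\langle\G\rangle\le C\eps^{-5/2}\eps^{3/4}\eps^2=C\eps^{1/4}.
\]
It remains to sum over the zeros in $V$, whose expected number is at most $C|V|$.
\end{proof}

Fix continuous compactly supported functions $f\ge0$ on $\R^2$ and $\chi$ on $(0,\infty)$, with $\int f=1$ and $0\le\chi\le1$. With $\G$ the collection of all cycles of $X$, define
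\[
\Phi(X)=\frac1\pi\int_0^\pi\sum_{\gamma\in\G_\theta}f(p(\gamma))\,\chi(\diam\gamma)\,d\theta .
\]
The cycles counted here lie in a fixed closed disc $\Delta$, and Lemma \ref{lem3.1} gives
\begin{equation}\label{3.11}
\Phi(X)\le C\int_\Delta|\nabla\alpha|\,dz .
\end{equation}

\begin{lemma}\label{lem3.5}
If $X^{(j)}\to X$ in $C^2$ on compact sets, and all zeros of $X$ are nondegenerate, then $\Phi(X^{(j)})\to\Phi(X)$.
\end{lemma}

\begin{proof}
We begin with the standard description of limit periodic sets, cf.\ \cite{Ro}. Let $\Gamma$ be a Hausdorff limit of counted closed orbits $\gamma_j$ of $X^{(j)}_{\theta_j}$, along a subsequence with $\theta_j\to\theta$. Then $\Gamma$ is compact, invariant under $X_\theta$, and has positive diameter. Like each $\gamma_j$, it meets a short open transversal at most once. If an orbit in $\Gamma$ accumulates at a regular point, it is therefore closed, the $\gamma_j$ close up after one turn near it, and $\Gamma$ equals this orbit. Otherwise every orbit in $\Gamma$ tends to a zero in both directions of time.

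Every zero in $\Gamma$ is a saddle. Indeed, a sink or a source has arbitrarily small neighborhoods whose boundaries remain transversal to the perturbed fields. Near a zero with nonreal eigenvalues, the perturbed orbits make a full turn within a small neighborhood. In both cases a closed orbit that comes close to the zero must be small.

Only countably many angles $\theta$ admit a saddle connection in $\Delta$, see \cite{ALGM}. Indeed, the saddles do not move with $\theta$, and the spl itting of a connection $z(t)$ has $\theta$-derivative equal to a nonzero multiple of the Melnikov integral
\[
\int_{-\infty}^\infty|X(z(t))|^2\exp\Big(-\int_0^t\dv X_\theta(z(t'))\,dt'\Big)dt>0 .
\]
So the angles at which two given local separatrices are joined within a given time are isolated. It follows that the union of all limits $\Gamma$ that contain a zero has area zero.

Let $Z$ be the finite set of zeros of $X$ in $\Delta$. Using a continuous cutoff in $\dist(\gamma,Z)$, split $\Phi=\Phi_l'+\Phi_l''$, where $\Phi_l'$ counts only cycles with $\dist(\gamma,Z)\ge1/(2l)$ and $\Phi_l''$ only cycles with $\dist(\gamma,Z)\le1/l$. Let $O_l$ be the closure of the union, over $j\ge l$, of the counted cycles of $X^{(j)}$ with $\dist(\gamma,Z)\le1/l$. The sets $O_l$ decrease to a set of area zero by the previous paragraph. Since the zeros of $X$ are nondegenerate, the functions $\nabla\arg X^{(j)}$ are bounded in $L^{3/2}(\Delta)$ for large $j$. Lemma \ref{lem3.1} gives
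\[
\limsup_{j\to\infty}\Phi_l''(X^{(j)})\le C|O_l|^{1/3}\to0\quad\text{as }l\to\infty .
\]
Also $\Phi_l''(X)\to0$ by dominated convergence.

Finally, fix $l$. The cycles counted by $\Phi_l'(X^{(j)})$ accumulate only on a compact collection of cycles of $X$, which is covered by finitely many local families $\gamma_y$. By the implicit function theorem, each of these families persists for $X^{(j)}$, contains all nearby cycles, and has angle function $\theta_j(y)\to\theta(y)$ in $C^1$. Formula \eqref{3.2} and a partition of unity give $\Phi_l'(X^{(j)})\to\Phi_l'(X)$.
\end{proof}

\begin{theorem}\label{thm3.6}
Let $\Xi_n$ be normalized Gaussian fields, let $U$ be open, and let $\lambda_n\to\infty$. Put $\Xi_{n,z}(u)=\Xi_n(z+u/\lambda_n)$, and assume the following.

\noindent{\rm(a)} The derivatives of $\Xi_{n,z}$ at $u=0$ up to order four have bounded variances, uniformly for large $n$ and for $z$ in compact subsets of $U$.

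\noindent{\rm(b)} For almost every $z\in U$, the covariance of a component of $\Xi_{n,z}$ converges pointwise to $k_z(u-v)$, where $k_z$ is smooth and is the Fourier transform of a measure whose support has interior points.

\noindent Then $0<\I(k_z)<\infty$ for these $z$, and every compact $E\subset U$ with $|\partial E|=0$ satisfies
\[
\lim_{n\to\infty}\lambda_n^{-2}\,\E[N(\Xi_n,E)]=\int_E\I(k_z)\,dz .
\]
\end{theorem}

\begin{proof}
Take $\chi=1$ on $[\eps,D]$. The integral $\lambda_n^2\int_E\Phi(\Xi_{n,z})\,dz$ counts each cycle $\gamma$ of $\Xi_n$ with the weight
\[
\chi(\lambda_n\diam\gamma)\;\lambda_n^2\int_Ef\big(\lambda_n(p(\gamma)-z)\big)\,dz\in[0,1].
\]
We apply Lemma \ref{lem3.4} after dilation by $\lambda_n$. It shows that the cycles within distance $O(1/\lambda_n)$ of $\partial E$ have expected number $o(\lambda_n^2)$. For all other cycles, the weight is $\chi(\lambda_n\diam\gamma)$ if $\gamma$ meets $E$, and $0$ if it does not. The first and third bounds of the lemma then give
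\begin{equation}\label{3.12}
\limsup_{n\to\infty}\Big|\lambda_n^{-2}\,\E[N(\Xi_n,E)]-\int_E\E[\Phi(\Xi_{n,z})]\,dz\Big|\le C(\eps^{1/8}+D^{-1}).
\end{equation}

By (a) and the compact embedding $H^4\subset C^2$ on discs, the laws of $\Xi_{n,z}$ are tight. By (b), they converge to the law of the stationary field $\Xi_z$ with covariance $k_z$. Lemma \ref{lem3.5} shows that $\Phi(\Xi_{n,z})\to\Phi(\Xi_z)$ in distribution. By \eqref{3.11}, these variables are bounded in $L^{3/2}$, uniformly for $z\in E$. Hence the integral in \eqref{3.12} tends to $\int_E\E[\Phi(\Xi_z)]\,dz$. Now let $\eps\to0$, $D\to\infty$ and $\chi\uparrow1$. Stationarity gives $\E[\Phi(\Xi_z)]\uparrow\I(k_z)$, and the limit relation follows.

Lemma \ref{lem3.4}, applied to $\Xi_z$, shows that $\I(k_z)$ is finite. Positivity follows from the barrier argument used in \cite{NS} and \cite{Lu}. A compactly supported distribution whose Fourier transform vanishes on an open set is zero, so the law of $\Xi_z$ has full support in $C^1$ on every disc. With positive probability, $\Xi_z$ is thus close on a disc to a field with a hyperbolic limit cycle, and has a limit cycle itself.
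\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2.4}]
Let $K_n(s,t)=\sum_{j<n}p_j(s)p_j(t)$, with partial derivatives $K_n^{(j,k)}$. The equilibrium density of $W$ is $\sigma_n(t)=(n/a_n)\sigma(t/a_n)$. We use the universality limit of Levin and Lubinsky \cite[Theorem 1.6]{LL}, as in \cite{LPX}. It states that for all $j,k\ge0$, uniformly for $t/a_n$ in compact subsets of $(-1,1)$,
\[
\frac{W^2(t)K_n^{(j,k)}(t,t)}{\sigma_n(t)^{j+k+1}}=\partial_u^j\partial_v^k\big[e^{q(u+v)}S(u-v)\big]_{u=v=0}+o(1),\qquad q=-\frac{W'(t)}{W(t)\sigma_n(t)} .
\]
The number $q$ is bounded on these sets, and the factor $e^{q(u+v)}$ cancels when a kernel is normalized to equal one on the diagonal.

Let $k_{n,x}(u,v)$ be this normalization of $K_n(a_n(x+u/n),a_n(x+v/n))$. We conclude that all its derivatives at the origin converge to those of $S(\sigma(x)(u-v))$, locally uniformly in $x\in(-1,1)$. By this uniformity and the Cauchy--Schwarz inequality,
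\[
\limsup_{n\to\infty}\ \sup|\partial_u^j\partial_v^kk_{n,x}(u,v)|\le(\pi\sigma(x))^{j+k},
\]
where the supremum is over any bounded set. Taylor's formula gives $k_{n,x}(u,v)\to S(\sigma(x)(u-v))$.

The covariance of a component of $X_n$ is a product of two such kernels. Hence Theorem \ref{thm3.6} applies to $X_n/\sqrt A$ with $U=(-1,1)^2$, $\lambda_n=n$ and $k_z(u)=S(\sigma(x)u_1)S(\sigma(y)u_2)$. Dilation by $\sqrt{\sigma(x)\sigma(y)}$ shows that $\I(k_z)=\sigma(x)\sigma(y)h(\sigma(x)/\sigma(y))$. The last paragraph of the previous proof gives $0<h(t)<\infty$ for every $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2.3}]
A component of $\Xi_n=X_n/(1+|z|^2)^{n/2}$ has covariance $(\Pi(z)\cdot\Pi(z'))^n$, where $\Pi(z)=(1,z)/\sqrt{1+|z|^2}$ maps the plane into the unit sphere. The pullback of the spherical metric is $q_z$, so $\sqrt{\det\Lambda}=n(1+|z|^2)^{-3/2}$. Derivatives of order $j$ of the corresponding field on the sphere have variance $O(n^j)$, while those of $\Pi$ are $O((1+|z|)^{-j})$. Hence derivatives of $\Xi_n$ of order $j$ have variance $O(n^j(1+|z|)^{-2j})$. Theorem \ref{thm3.6} applies with $U=\R^2$, $\lambda_n=\sqrt n$ and $k_z=e^{-q_z/2}$, and gives
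\begin{equation}\label{3.13}
\lim_{n\to\infty}\frac1n\,\E\big[N(X_n,\{|z|\le R_0\})\big]=\int_{|z|\le R_0}\I(k_z)\,dz>0
\end{equation}
for each $R_0\ge1$. It remains to estimate the cycles far from the origin.

Let $R\ge1$, $n\ge64$, and dilate the annulus $R\le|z|\le2R$ by $\sqrt n/R$. Lemma \ref{lem3.4} applies to its image with $M$ absolute, $\omega=C/R$, $|V|\le Cn$, and
\[
\eps=R^{-1/12},\qquad D=\min\{R^{1/4},\sqrt n/8\}.
\]
The expected number of limit cycles meeting the annulus is therefore at most $C(nR^{-1/96}+\sqrt n)$. Put $R_n=\exp(n^{1/4})$. Summing over dyadic annuli, we obtain
\begin{equation}\label{3.14}
\E\big[N(X_n,\{R_0\le|z|\le R_n\})\big]\le C\big(nR_0^{-1/96}+n^{3/4}\big).
\end{equation}

We claim that with probability $1-O(e^{-cn^{1/4}})$, no rotation of $X_n$ has a closed orbit contained in $\{|z|>R_n\}$. By \eqref{3.10}, the probability that $X_n$ has a zero in this region is at most $n/R_n$.

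Let $m=\lfloor n^{1/4}\rfloor$ and $\ph_j=\pi j/m$, $0\le j<m$. Let $\zeta_j$ be $e^{-i\ph_j}$ times the value at $e^{i\ph_j}$ of the homogeneous part of $X_n$ of degree $n$. These complex Gaussian variables satisfy $\E[|\zeta_j|^2]=2$, and their correlations have modulus at most $\cos^n(\pi/m)\le e^{-c\sqrt n}$. For large $n$, the eigenvalues of their covariance matrix lie between $2-2/m$ and $2+2/m$. Their joint density is then at most $C$ times that of independent complex Gaussian variables of variance $2+2/m$. So with probability $1-O(e^{-cm})$, each cube root of unity is within $1/10$ of some $\zeta_j$.

With probability $1-O(e^{-n})$, all the variables $\xi_j,\xi_j'$ are at most $n$ in modulus. By the Cauchy--Schwarz inequality, the homogeneous part of degree $n-l$ is then at most $2n^{3/2}\binom nl^{1/2}$ on the unit circle. Hence
\[
\big|s^{-n}e^{-i\ph_j}X_n(se^{i\ph_j})-\zeta_j\big|\le Cn^2/R_n<1/10,\qquad s\ge R_n .
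\]
After multiplication by any $e^{i\theta}$, one cube root of unity has imaginary part at least $1/2$, and another has imaginary part at most $-1/2$. Thus in $\{|z|\ge R_n\}$, every rotation of $X_n$ crosses one of the rays $\arg z=\ph_j$ only counterclockwise, and another only clockwise. A closed orbit in $\{|z|>R_n\}$ would surround a zero, and hence the disc $|z|\le R_n$. It would have to cross both rays in the same direction, which is impossible. This proves the claim.

We use Theorem \ref{thm2.1} on the exceptional event. The expected number of limit cycles contained in $\{|z|>R_n\}$ is then at most $Cn^6(\log n)e^{-cn^{1/4}}=o(1)$. Combining this with \eqref{3.13} and \eqref{3.14}, we find that $\E[N(X_n)]=O(n)$, so that $c_K=\int_{\R^2}\I(k_z)\,dz$ is finite and positive. Letting $n\to\infty$ and then $R_0\to\infty$ completes the proof.
\end{proof}

\end{document}
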